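# The Sakellaridis–Venkatesh conjecture for real symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real reductive symmetric space $X$, we decompose the whole of $L^2(X(\mathbb R))$ over the tempered parameters of an explicit $L$-group of $X$, with fibres in the corresponding Arthur packets. This proves the local conjecture of Sakellaridis and Venkatesh for these spaces. When $X$ has no roots of type N, we determine the fibres exactly by a condition on characters of component groups.

## 1. Introduction

Let $G$ be a connected reductive group over $\mathbb R$ and $\sigma$ an involution of $G$ defined over $\mathbb R$. Let $H$ be a real algebraic group with $(G^\sigma)^0\subset H\subset G^\sigma$, and put $X=G/H$.

Sakellaridis and Venkatesh [SV] attach to $X$ a dual group $\check G_X$ and a morphism $\check G_X\times SL_2\to\check G$. Their local conjecture [SV, §16], formulated for split $p$-adic groups, says that $L^2(X)$ is a direct integral over tempered parameters in $\check G_X$, with fibres in the associated Arthur packets. Its strong form predicts that the fibres are multiplicity-free and, after summing over pure inner forms, nonzero.

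### Previous results

- Knop and Schalke [KS] constructed $\check G_X$ and its morphism in general. They studied the Galois action but left the definition of the $L$-group open. The question is pursued in [BZSV, §4.8].
- Moeglin and Renard [MR] verified the conjecture for the *discrete* spectrum of thirteen families of *classical* real symmetric spaces, finding the $L$-group case by case. They observed that occurrence in $L^2(X)$ can be read from component-group characters, but found no uniform rule.
- The conjecture for the full spectrum was known for particular families. Examples are groups, low-rank spaces accessible by theta correspondence [GG], and $GL_n(\mathbb C)/GL_n(\mathbb R)$ [BP]. Harris and Oshima [HO] related the asymptotic support of the spectrum to the moment map.

### New results

In §2 we define, by one construction for all $X$, a group ${}^LG_X=\check G_X\rtimes W_{\mathbb R}$ and a morphism
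$$\iota:{}^LG_X\times SL_2(\mathbb C)\to{}^LG .$$
For split $G$ these are the objects of [SV] and [KS]. In general the Galois action need not preserve a pinning, as anticipated in [KS, §10] and [MR, §7].

Let $\mathcal P$ be the set of $\check G_X$-conjugacy classes of tempered parameters $\phi:W_{\mathbb R}\to{}^LG_X$, with its natural measure class. Put $\psi_\phi=\iota\circ(\phi\times\mathrm{id})$ and $S_\phi=Z_{\check G_X}(\phi)$. Arthur packets are those of [ABV].

**Theorem A.** *For every $X$ there is a unitary equivalence*
$$L^2(X(\mathbb R))\cong\int_{\mathcal P}^{\oplus}\mathcal H_\phi\,d\phi ,$$
*where $\mathcal H_\phi$ is a finite, possibly empty, direct sum of members of the Arthur packet of $\psi_\phi$. The discrete spectrum comes from the $\phi$ for which $S_\phi$ is finite.*

Almost every $\phi$ is *regular* (§3). The packet is then given by a finite family of unitary representations $\pi(a,\phi)$, where $a$ runs over the real coadjoint orbits in one complex orbit. Once a base point $a_0$ is chosen, each $a$ carries the usual character $\langle a,\cdot\rangle$ of the centralizer of $\psi_\phi$. We pull this character back to $S_\phi$.

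**Theorem B.** *Suppose $X$ has no roots of type N (§2.1). For regular $\phi$ there is a character $\omega_\phi$ of $\pi_0(S_\phi)$ such that Theorem A holds with*
$$\mathcal H_\phi=\bigoplus_{a\,:\ \langle a,\cdot\rangle|_{S_\phi}=\omega_\phi}\pi(a,\phi).$$
*The orbits in this sum are exactly those in the moment image of $iT^*X(\mathbb R)$. The formula holds for all pure inner forms, with the same $\omega_\phi$.*

This has the shape that Prasad [P] conjectured for Galois pairs.

**Theorem C.** *Suppose in addition that $G$ is quasi-split. For each regular $\phi$ there is a base point $a_0$ with $\pi(a_0,\phi)\ne0$ for which $\omega_\phi$ is the restriction of the explicit weight $Y$ defined in (7.1). If $G$ is split and the colours of $X$ (its Borel-stable prime divisors) are defined over $\mathbb R$, then $\omega_\phi=1$ and $\mathcal H_\phi\neq0$ for every regular $\phi$.*

Without the hypothesis on colours, nonvanishing can fail on all pure inner forms at once (§7).

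**Scope.** Theorem B gives multiplicity-freeness with the packet regarded as an indexed family: each index occurs at most once. In the weakly good range, and so always when the Arthur $SL_2$ is trivial, the nonzero $\pi(a,\phi)$ are known to be irreducible and pairwise inequivalent. I do not prove this for the remaining parameters. The preprint [AIMV] is used only in Proposition 4, to identify the family $\pi(a,\phi)$ with the packet of [ABV].

**Method.** The known Plancherel theorem describes the spectrum by characters of Levi subgroups $L$ whose restriction to $L\cap H$ is a certain sign. On the dual side, Weyl group representatives in $\check G_X$ differ from the Tits representatives in $\check G$ by another sign. We compute both signs by summing one root from each pair $\{\alpha,-\sigma\alpha\}$, and show that they correspond under Langlands duality (Proposition 7). The only classification we use directly is the list of Satake diagrams of rank one.

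## 2. The $L$-group

### 2.1. Roots

Lie algebras are complex unless stated otherwise. For $x\in X(\mathbb C)$, let $H_x$ be its stabilizer and $\sigma_x$ the corresponding involution. A *triple* $(x,A,Q)$ consists of:

- a point $x\in X(\mathbb C)$;
- a torus $A$, maximal among those inverted by $\sigma_x$;
- a parabolic $Q$ with Levi factor $L=Z_G(A)$, such that $\sigma_xQ$ is opposite to $Q$.

All triples are conjugate under $G(\mathbb C)$, and $L_{\rm der}\subset H_x$ [Vu].

Choose a maximal torus and a Borel subgroup with $A\subset T\subset B\subset Q$. Let $\Phi$ be the root system and $W$ the Weyl group. The based root datum of $G$ acquires a canonical involution $\sigma$, a subsystem $\Phi_L$, and a lattice
$$\Lambda_0=X^*(L/L\cap H_x).$$
All three are preserved by the Galois action $\delta$ on the based root datum. Write $\alpha^*=-\sigma\alpha$. The involution $*$ permutes $\Phi^+\setminus\Phi_L$, and $\Lambda_0$ has finite index in its fixed lattice.

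Let $W_X$ be the Weyl group of the restricted root system. Each element has a unique lift to $W$ preserving $\Phi_L^+$, so we regard $W_X$ as a subgroup of $W$. It commutes with $*$. For $w\in W$ put
$$I(w)=\{\alpha>0:w^{-1}\alpha<0\}.$$
For $w\in W_X$, this is the set of roots lying over the restricted inversion set of $w$. Hence $I(w)$ is $*$-stable, and reduced products in $W_X$ remain reduced in $W$.

Fix a simple restricted root. In the Satake diagram take all black nodes and the white nodes above this root, and keep the components that contain a white node. The result is one of the following diagrams [Ara], in Bourbaki's notation.

| Diagram | White nodes | $\gamma$ |
|---|---|---|
| $A_n$, $n\ge1$ | $\alpha_1,\alpha_n$ | $\alpha_1+\dots+\alpha_n$ |
| $B_n$, $n\ge2$ | $\alpha_1$ | $\epsilon_1$ |
| $C_n$, $n\ge3$ | $\alpha_2$ | $\epsilon_1+\epsilon_2$ |
| $F_4$ | $\alpha_4$ | $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ |
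| $D_n$, $n\ge2$ | $\alpha_1$ (both nodes if $n=2$) | $2\epsilon_1$ |

On the span of this diagram, $\sigma$ is the reflection in $\gamma$. Let $\Delta_X$ be the set of these elements $\gamma$, and put
$$\Lambda=\Lambda_0+\mathbb Z\Delta_X .$$
We say that $X$ has *no roots of type N* if $\Lambda=\Lambda_0$.

In the first four rows $\gamma$ is a short root, and the simple reflection $s_\gamma\in W_X$ is the root reflection. In the last row $\gamma=\gamma_1+\gamma_2$ with $\gamma_1=\epsilon_1-\epsilon_n$ and $\gamma_2=\gamma_1^*=\epsilon_1+\epsilon_n$, and $s_\gamma=s_{\gamma_1}s_{\gamma_2}$. There we let $\check\gamma$ be the common restriction of $\check\gamma_1$ and $\check\gamma_2$ to $\Lambda$. In every row $s_\gamma\mu=\mu-\langle\mu,\check\gamma\rangle\gamma$ for $\mu\in\Lambda$, so $W_X$ preserves $\Lambda$ and $\mathbb Z\Delta_X$.

**Lemma 1.** *The $*$-fixed part of $\mathbb Z\Phi$ is $\mathbb Z\Delta_X$.*

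*Proof.* The table shows that $\alpha+\alpha^*\in\mathbb Z\Delta_X$ for simple roots $\alpha$, and hence for all $\alpha\in\mathbb Z\Phi$. A $*$-fixed root is $W_X$-conjugate to a root proportional to some $\gamma\in\Delta_X$. By the table that root is $\pm\gamma$. So $*$-fixed roots also lie in $\mathbb Z\Delta_X$.

Let $\rho_L$ be the half-sum of $\Phi_L^+$, and let $\Phi'$ be the set of roots orthogonal to $\rho_L$. This is a $*$-stable Levi subsystem disjoint from $\Phi_L$, so $*$ permutes its simple roots. It contains $\gamma$ in the first four rows, and $\gamma_1,\gamma_2$ in the last.

A $*$-fixed element of $\mathbb Z\Phi$ lies in $\mathbb Q\Delta_X$, hence in $\mathbb Q\Phi'\cap\mathbb Z\Phi=\mathbb Z\Phi'$. It is therefore an integral combination of $*$-orbit sums of simple roots of $\Phi'$. These lie in $\mathbb Z\Delta_X$ by the first paragraph. ∎

### 2.2. The group

The following is an explicit version of the folding construction of [KS]. Fix a $\delta$-stable pinning of $\check G$. Let $\check G_{\rm sc}$ be the simply connected cover of its derived group. Its maximal torus $\check T_{\rm sc}$ has cocharacter lattice $\mathbb Z\Phi$. For $R\subset\Phi$ put
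$$\kappa_R=\sum_{\alpha\in R}\alpha .$$

Let $n(w)\in\check G_{\rm sc}$ be the Tits lift of $w\in W$. It is $\delta$-equivariant and multiplicative on reduced products. By induction on length (compare [LS, §2.1]),
$$n(w)\,n(w^{-1})=\kappa_{I(w)}(-1).\tag{2.1}$$
If $w$ carries a simple root to a simple root, then $n(w)$ matches their pinning vectors [Sp, 9.3.5]. Let $\eta$ be the principal $SL_2$ of $\check L$ defined by the pinning. It follows that $\eta$ commutes with $\delta$ and with $n(w)$ for every $w\in W_X$.

For each $\gamma\in\Delta_X$ we define an $\mathfrak{sl}_2$-triple $(e_\gamma,\gamma,f_\gamma)$, generating a subgroup $\check G_\gamma\subset\check G_{\rm sc}$. In the first four rows we take the root $SL_2$ of $\check\gamma$. In type $D_n$, let $e_i,f_i$ be the Chevalley generators, put $u=s_1\cdots s_{n-2}$, and set
$$e_\gamma=\operatorname{Ad}n(u)(e_{n-1}-e_n),\qquad f_\gamma=\operatorname{Ad}n(u)(f_{n-1}-f_n).$$
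We keep the minus sign when $n=2$.

**Lemma 2.** *The $\check G_\gamma$ generate a simply connected semisimple group $\check G_X^1$ with simple coroots $\Delta_X$ and maximal torus $\check A^1=\mathbb Z\Delta_X\otimes\mathbb C^\times\subset\check T_{\rm sc}$. This group is $\delta$-stable and commutes with $\eta$.*

*Proof.* For $\gamma\ne\gamma'$ we have $[e_\gamma,f_{\gamma'}]=0$, because any weight of this bracket would have coefficients of both signs on the white nodes. Also $[\gamma,e_{\gamma'}]=\langle\gamma,\check\gamma'\rangle e_{\gamma'}$, and similarly for $f_{\gamma'}$. The Serre relations follow from $\mathfrak{sl}_2$-theory. So the group is semisimple with simple coroots $\Delta_X$. By Lemma 1, $\check A^1$ embeds in $\check T_{\rm sc}$, so the group is simply connected. The definition gives $\delta\check G_\gamma=\check G_{\delta\gamma}$.

Black nodes outside the diagram of $\gamma$ are not adjacent to it, so commutation with $\eta$ can be checked inside that diagram. In the first four rows $\check\gamma$ is long and orthogonal to the black coroots, hence strongly orthogonal to them.

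In type $D_n$, use the pinned involution of $\mathfrak{so}_{2n}$ exchanging the last two nodes. Its $(-1)$-eigenspace is the standard module of $\mathfrak{so}_{2n-1}$, with highest and lowest vectors $e_\gamma$ and $f_\gamma$. These vectors are killed by $\mathfrak{so}_{2n-3}$, which contains the principal triple of the black subdiagram. ∎

The torus $\check A_X=\Lambda\otimes\mathbb C^\times$ maps to $Z(\check L)$ and normalizes each $\check G_\gamma$. Define
$$\check G_X=(\check G_X^1\rtimes\check A_X)/\check A^1,\qquad {}^LG_X=\check G_X\rtimes W_{\mathbb R}.$$
Here $\check A^1$ is embedded antidiagonally and $W_{\mathbb R}$ acts through $\delta$. Define $\iota$ by the natural map on $\check G_X$, the identity on $W_{\mathbb R}$, and $\eta$ on $SL_2$.

A *half* of a $*$-stable set of roots is a subset containing one element of each two-element $*$-orbit, and no $*$-fixed root.

**Lemma 3.** *Let $w\in W_X$ and let $R$ be a half of $I(w)$. Then $\kappa_R(-1)\,n(w)\in\check G_X^1$, and $\kappa_R(-1)$ centralizes $\check L$.*

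*Proof.* Changing $R$ multiplies $\kappa_R(-1)$ by elements $(\alpha+\alpha^*)(-1)\in\check A^1$. So the choice of $R$ does not matter. For a reduced product we have $I(w_1w_2)=I(w_1)\sqcup w_1I(w_2)$. It therefore suffices to prove the first assertion for $w=s_\gamma$.

In the first four rows, choose a reduced expression $s_\gamma=us_\alpha u^{-1}$ with $\alpha$ simple. Then
$$I(s_\gamma)=I(u)\sqcup\{\gamma\}\sqcup(-s_\gamma I(u)).$$
Since $-s_\gamma=*$ on this subsystem, $R=I(u)$ is a half. By (2.1),
$$n(s_\gamma)=\big[n(u)n(s_\alpha)n(u)^{-1}\big]\,\kappa_R(-1).$$

In type $D_n$ the expression $s_\gamma=us_{n-1}s_nu^{-1}$ is reduced. We have $I(s_\gamma)=\{\epsilon_1\pm\epsilon_k:2\le k\le n\}$, and $R=I(u)\cup\{\gamma_2\}$ is a half. By (2.1),
$$n(s_\gamma)=\big[n(u)n(s_{n-1})n(s_n)^{-1}n(u)^{-1}\big]\,\kappa_R(-1).$$

In both cases the bracket lies in $\check G_\gamma$. It equals $n(s_\gamma)\kappa_R(-1)=\kappa_{-s_\gamma R}(-1)\,n(s_\gamma)$, and $-s_\gamma R$ is again a half. This proves the first assertion.

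Finally, $\check G_X^1$ and $n(w)$ both commute with $\eta$. So does the torus element $\kappa_R(-1)$, which is therefore killed by every simple root of $\check L$. ∎

## 3. Parameters and packets

### 3.1. Regular parameters

Write $W_{\mathbb R}=\mathbb C^\times\sqcup j\mathbb C^\times$. Let $\mathcal C$ be the set of $c=\lambda+i\nu$, with $\lambda\in\Lambda_{\mathbb Q}$ and $\nu\in\Lambda_{\mathbb R}$, satisfying the following conditions.

- The element $\nu$ is dominant and $\delta$-fixed. Put $J=\{\gamma\in\Delta_X:\gamma\perp\nu\}$, let $w$ be the longest element of $W_J\subset W_X$, and put $\tau=w\delta$.
- The involution $\tau$ acts by $-1$ on $J$ and on $\lambda$.
- We have $\langle\lambda,\check\gamma\rangle>0$ for all $\gamma\in J$.

The stabilizer of $c$ in $W$ is $W_L$. Give $\mathcal C$ counting measure in $(J,\lambda)$ and Lebesgue measure in $\nu$.

Let $\mathcal P(c)$ be the finite set of classes of parameters with
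$$\phi(z)=(z/|z|)^{2\lambda}\,|z|^{2i\nu}\qquad(z\in\mathbb C^\times).$$
Here and below we omit the factor $\rtimes z$. We call these parameters *regular*.

The natural measure class on $\mathcal P$ is obtained by twisting discrete parameters of Levi subgroups by unramified unitary characters. Such a discrete parameter has $\phi(\mathbb C^\times)$ regular in the Levi, because an involution of a nontrivial connected semisimple group has infinitely many fixed points. Discreteness then forces $\phi(j)$ to negate the roots of the Levi. For almost every twist, the Levi is the centralizer of $\nu$. So almost all parameters are regular, and the measure class is $dc$ times counting measure on $\mathcal P(c)$.

Say that a parameter has *type $\tau$* if $\phi(\mathbb C^\times)\subset\check A_X$ and $\phi(j)$ normalizes $\check A_X$ and acts on it by $\tau$. For $\phi\in\mathcal P(c)$ the centralizer of $\phi(\mathbb C^\times)$ is $\check A_X$, and $\phi(j)$ sends $(\lambda,\nu)$ to $(-\lambda,\nu)$. Hence $\phi$ has type $\tau$, and $S_\phi=\check A_X^\tau$.

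Let $A_c$ be the real torus with character lattice $\Lambda$ and Galois action $\tau$.

### 3.2. The representations

Let $\Omega_c$ be the set of elements of $i\mathfrak g(\mathbb R)^*$ that are conjugate to $c$ under $G(\mathbb C)$. Given $a\in\Omega_c$, choose a Borel pair that identifies $a$ with $c$. The following groups depend only on $a$:

- the centralizer $L_a$ of $a$, and the standard parabolic $Q_a$ with this Levi factor;
- the centralizer $M_a$ of $\nu$, and the standard parabolic $P_a$ with this Levi factor.

The groups $L_a$, $M_a$ and $P_a$ are real. The nilradical $\mathfrak u$ of $\mathfrak q_a\cap\mathfrak m_a$ has roots $U=I(w)$. Put $\rho_U=\frac12\kappa_U$.

For a real maximal torus $T\subset L_a$, the Galois action on $X^*(T)$ lies in $W\delta$ and sends $(\lambda,\nu)$ to $(-\lambda,\nu)$. It therefore lies in $W_L\tau$. In particular, the surjection $L_a\to A_c$ is defined over $\mathbb R$.

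Choose a Cartan involution $\theta$ fixing $\lambda$ and negating $\nu$. Write $K=G(\mathbb R)^\theta$ and $\mathfrak g=\mathfrak k\oplus\mathfrak p$. For a unitary character $\chi$ of $L_a(\mathbb R)$ with $d\chi=a-\rho_U$, put
$$\pi(a,\chi)=\operatorname{Ind}_{P_a(\mathbb R)}^{G(\mathbb R)}A_{\mathfrak q_a\cap\mathfrak m_a}(\chi).$$
Cohomological induction is normalized as in [KV], so the bottom layer has highest weight $\chi\otimes\det_{\mathfrak u\cap\mathfrak p}$. The character $\chi$ is in the fair range. Thus $\pi(a,\chi)$ is unitary of finite length, possibly zero.

The Adams–Johnson embedding ${}^LL_a\to{}^LG$ ([AJ], [Art, §5]) is given on the Weil group by
$$\xi(z)=(z/|z|)^{2\rho_U},\qquad \xi(j)=n(w)\rtimes j .$$
If $\phi$ has type $\tau$, Lemma 3 shows that $\iota\phi=b_\phi\,\xi$ for a cocycle $b_\phi:W_{\mathbb R}\to Z(\check L)$. Let $\chi_{a,\phi}$ be the character of $L_a(\mathbb R)$ that Langlands attaches to $b_\phi$. For $\phi\in\mathcal P(c)$ its differential is $a-\rho_U$, and we put
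$$\pi(a,\phi)=\pi(a,\chi_{a,\phi}).$$

The centralizer of $\psi_\phi$ is $Z(\check L)^\tau$. Fix $a_0\in\Omega_c$. The real orbits in $\Omega_c$, taken over all pure inner forms, are indexed by $H^1(\mathbb R,L_{a_0})$. Kottwitz's map [K2]
$$H^1(\mathbb R,L_{a_0})\to\pi_0(Z(\check L)^\tau)^\vee$$
defines the characters $\langle a,\cdot\rangle$.

**Proposition 4.** *Let $\phi\in\mathcal P(c)$. The Arthur packet of $\psi_\phi$ for $G(\mathbb R)$ consists of the irreducible constituents of the $\pi(a,\phi)$, for $a\in\Omega_c/G(\mathbb R)$.*

*Proof.* For an Arthur parameter $\psi$ and an element $s$ of its centralizer, [ABV] defines a virtual character $\Theta_\psi(s)$. It is a combination of members of the packet, and every member occurs when $s=1$.

Let $M_1$ and $M_2$ be dual to the centralizers of $\psi(\mathbb R_{>0})$ and $\psi(\mathbb C^\times)$. Let $\psi_2$ be $\psi$ regarded as a parameter for $M_2$. The Jordan decomposition theorem of [AIMV] states that $\Theta_\psi(s)$ is obtained, up to sign, from $\Theta_{\psi_2}(s)$ in two steps. One takes the Euler characteristic of cohomological induction to $M_1$, and then real parabolic induction to $G$.

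That theorem is phrased using a double cover of $M_2$. Untwisting by $\rho_U$ gives the embedding $\xi$. Indeed, the normalization is fixed by requiring that, in the good range and for quasi-split $M_2$, the induced module have the Langlands parameter attached to $\psi$. The Adams–Johnson embedding has this property.

For $\psi=\psi_\phi$ we have $M_2=L$, and the $SL_2$ is principal in $\check L$. After a central twist, [ABV, Theorem 27.18] shows that the packet of $\psi_2$ consists of the single character $\chi_{a,\phi}$ on each form $L_a$. On $G(\mathbb R)$, therefore, $\Theta_\psi(s)$ is a nonzero multiple of
$$\sum_a(-1)^{\dim(\mathfrak u\cap\mathfrak p)}\langle a,s\rangle\,\pi(a,\phi),$$
where $\mathfrak u\cap\mathfrak p$ depends on $a$. Taking $s=1$ shows that every member of the packet is a constituent of some $\pi(a,\phi)$.

For the converse take $s=\eta(-1)$. Then $\langle a,s\rangle$ is the ratio of Kottwitz signs $(-1)^{q(L_a)-q(L_{a_0})}$, where $q$ is half the dimension of the Riemannian symmetric space [K1]. The groups $M_a$ are all conjugate over $\mathbb R$, and
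$$q(M_a)=q(L_a)+\dim(\mathfrak u\cap\mathfrak p).$$
So all the coefficients are equal, and no constituent cancels. ∎

## 4. The Plancherel theorem on the cotangent bundle

For $a\in\Omega_c$ put $X_a=\{x\in X:a|_{\mathfrak h_x}=0\}$. This fibre of the moment map is defined over $\mathbb R$.

**Lemma 5.** *The variety $X_a$ is a torsor under the quotient torus of $L_a$ with character lattice $\Lambda_0$.*

*Proof.* It is nonempty because $c\in\Lambda_{\mathbb C}$. Let $x\in X_a(\mathbb C)$. The semisimple element $a$ is negated by $\sigma_x$, so it lies in $\mathfrak a^*$ for some maximal $\sigma_x$-inverted torus $A$. Comparing dimensions gives $Z_G(A)=L_a$. Hence $(x,A,Q_a)$ is a triple. Two such triples are conjugate by an element normalizing both $Q_a$ and $L_a$, and such an element lies in $L_a$. ∎

For $x\in X_a(\mathbb R)$ we may choose $\theta$ to commute with $\sigma_x$. Let $\mathcal E(x,a)$ be the finite set of unitary characters $\chi$ of $L_a(\mathbb R)$ satisfying
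$$d\chi=a-\rho_U,\qquad \chi\cdot{\det}_{\mathfrak u\cap\mathfrak p}=1\ \text{ on }L_a\cap H_x\cap K.\tag{4.1}$$

**Proposition 6.** *There is a unitary equivalence*
$$L^2(X(\mathbb R))\cong\int_{\mathcal C}^\oplus\ \bigoplus_{a\in\Omega_c/G(\mathbb R)}\ \bigoplus_{x\in X_a(\mathbb R)/L_a(\mathbb R)}\ \bigoplus_{\chi\in\mathcal E(x,a)}\pi(a,\chi)\;dc .$$

*Proof.* This is a reformulation of known theorems, with attention to disconnected groups. It suffices to treat one orbit $G(\mathbb R)/H(\mathbb R)$. Fix $\theta$ commuting with $\sigma$.

*Reduction to discrete series.* Let $\mathfrak b$ be a maximal abelian subspace of the real points of $\mathfrak p^{-\sigma}$. Let $W_{\mathfrak b}$ be its Weyl group, and $W_H$ the image of $N_{K\cap H}(\mathfrak b)$ in $W_{\mathfrak b}$. Each $\nu\in\mathfrak b^*$ defines a real parabolic $P_\nu={}^\circ M_\nu A_\nu N_\nu$. The Plancherel theorem of Delorme [D] and van den Ban–Schlichtkrull [BS] gives
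$$L^2(G(\mathbb R)/H(\mathbb R))\cong\int^\oplus_{\mathfrak b^*/W_H}\operatorname{Ind}_{P_\nu}^{G(\mathbb R)}\Big(L^2_{\rm disc}({}^\circ M_\nu/{}^\circ M_\nu\cap H)\otimes e^{i\nu}\Big)\,d\nu .$$
Here $d\nu$ is the sum of Lebesgue measures on the strata of the root arrangement. The usual statement integrates over $\mathfrak b^*/W_{\mathfrak b}$ and sums over $\operatorname{Stab}(\nu)\backslash W_{\mathfrak b}/W_H$, which is the same thing.

*Connected groups.* Write $N={}^\circ M_\nu$ and $C=N\cap H\cap K$. In this step and the next, $H$, $K$ and $L$ denote intersections with $N$.

Suppose first that $N$ and $H$ are connected. The theorem of Flensted-Jensen and Oshima–Matsuki [FJ, OM], in the form given in [V] and recalled in [MR, §2.4], states that
$$L^2_{\rm disc}(N/H)\cong\bigoplus_{(\lambda,\chi)}A_{\mathfrak q}(\chi).\tag{4.2}$$
Here $\lambda$ runs over the $C$-classes of regular imaginary linear forms on compact Cartan subspaces, $\mathfrak q=\mathfrak l+\mathfrak u$ is defined by $\lambda$, and $\chi$ satisfies (4.1) with $a=\lambda$.

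We need one feature of the construction (see also [Bi]). Flensted-Jensen duality and the Poisson transform identify the $K$-finite part of the summand with distributions supported on the compact orbit $C/(L\cap C)$ in the dual flag manifold. These are the sections of the $\mathcal D$-module on the closed $K_{\mathbb C}$-orbit that realizes $A_{\mathfrak q}(\chi)$. Its part of transversal order zero is the line bundle with fibre
$$\mu=\chi\otimes{\det}_{\mathfrak u\cap\mathfrak p},$$
and corresponds to functions times the invariant measure on $C/(L\cap C)$. All these identifications commute with automorphisms of $(N,H,K,\lambda)$. Such an automorphism preserves the invariant measure, so it acts trivially on the fibre $\mu$.

*Disconnected groups.* We claim that (4.2) holds in general. Let a subscript $e$ denote the identity component, and put
$$N'=N_eC,\qquad \tilde N=(N_e\rtimes C)/C_e,$$
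with $C_e$ embedded antidiagonally. The group $\tilde N$ acts on $N_e/H_e$. Elements of $(\mathfrak k^{-\sigma})(\mathbb R)$ that are conjugate under $N_e$ are conjugate under $C_e$. Hence the stabilizer of $\lambda$ in $\tilde N$ is $\tilde L=L_e\cdot(L\cap C)$.

By the previous step, $L^2_{\rm disc}(N_e/H_e)$ is a sum over $C$-classes of $\lambda$ of cohomologically induced $\tilde N$-modules. The inducing character $\tilde\chi$ of $\tilde L$ is the one for which $\mu$ is trivial on $L\cap C$.

The kernel $F$ of $\tilde N\to N'$ is finite and lies in $\tilde L$, and $L^2(N'/H)=L^2(N_e/H_e)^F$. Taking invariants keeps exactly the summands for which $\tilde\chi$ descends to a character $\chi'$ of $L\cap N'$. This proves (4.2) for $N'$.

Inducing from $N'$ to $N$ replaces $\chi'$ by $\operatorname{Ind}_{L\cap N'}^L\chi'$. The commutator subgroup of $L$ is connected semisimple, so $\chi'$ is trivial on it. The induced representation is therefore the sum of all extensions of $\chi'$, each occurring once. This proves the claim.

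*Reindexing.* The spectrum is now indexed by $(K\cap H)$-classes of triples $(\nu,\lambda,\chi)$. Put $a=\lambda+i\nu$. A semisimple $H(\mathbb R)$-orbit in $i\mathfrak h^\perp(\mathbb R)$ contains exactly one $(K\cap H)$-orbit of elements whose $\mathfrak k$- and $\mathfrak p$-components commute [RS].

The elements $a$ that arise are regular in a real Cartan subspace, and every restricted root vanishing on $\nu$ is imaginary. Together with the rationality of $\lambda$, which the existence of $\chi$ forces, this says exactly that $a\in\Omega_c$ for some $c\in\mathcal C$.

Summing over the orbits in $X(\mathbb R)$ gives the $G(\mathbb R)$-classes of pairs $(x,a)$ with $x\in X_a(\mathbb R)$. The stabilizer of $a$ is $L_a(\mathbb R)$, and the formula follows. ∎

## 5. Matching the two signs

Let $m_a$ be the index of the image of $L_a(\mathbb R)$ in $A_c(\mathbb R)$. It is finite.

**Proposition 7.** *Let $a\in\Omega_c$ and $x\in X_a(\mathbb R)$. Each $\chi\in\mathcal E(x,a)$ equals $\chi_{a,\phi}$ for exactly $m_a$ classes $\phi\in\mathcal P(c)$. If $X$ has no roots of type N, then $\chi_{a,\phi}\in\mathcal E(x,a)$ for every $\phi\in\mathcal P(c)$.*

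*Proof.* Write $L=L_a$ and $L_0=\ker(L\to A_c)$. Then $L_0\subset L\cap H_x$, with equality when there are no roots of type N.

Let $T\subset L$ be a $\theta$-stable, maximally split maximal torus, and put $T_0=T\cap L_0$. The torus $T$ is $\sigma_x$-stable because $L_{\rm der}\subset H_x$. Galois acts on $X^*(T)$ by $-\theta\in W_L\tau$. The involutions $\theta$ and $*$ commute, and both permute $U$.

Choose a half $R$ of $U$ and put
$$R'=\{\alpha\in R:\theta\alpha\notin R\},\qquad\kappa=\kappa_R,\qquad\kappa'=\kappa_{R'},\qquad\beta=\kappa'+\kappa'^*.$$
The set $R\setminus R'$ is $\theta$-stable, and $R'$ is stable under $\alpha\mapsto\theta\alpha^*$. Therefore
$$\theta(\kappa-\kappa')=\kappa-\kappa',\qquad\theta\kappa'=\kappa'^*.\tag{5.1}$$

*Step 1: a parameter of type $\tau$.* By Lemma 3, $y=\kappa(-1)n(w)$ lies in $\check G_X^1$, and $W_L$ fixes $\kappa(-1)$. So $\tau$ acts on $\kappa(-1)$ as $-\theta$ does. Since $w$ is a $\delta$-fixed involution, (2.1) and (5.1) give
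$$y\,\delta(y)=(\kappa-\theta\kappa+2\rho_U)(-1)=(\beta+2\rho_U)(-1).$$
By Lemma 1, $\beta+2\rho_U\in\mathbb ZJ$. This is therefore an identity in $\check G_X^1$, and it passes to $\check G_X$. As $\tau=-1$ on $J$, the formulas
$$\phi_0(z)=(z/|z|)^{\beta+2\rho_U},\qquad\phi_0(j)=y\rtimes j$$
define a parameter of type $\tau$. Its cocycle is
$$b_{\phi_0}(z)=(z/|z|)^\beta,\qquad b_{\phi_0}(j)=\kappa(-1).$$
Put $\chi_0=\chi_{a,\phi_0}$.

*Step 2: $\chi_0=\kappa'/|\kappa'|$ on $T(\mathbb R)$.* The parameter of $\chi_0|_{T(\mathbb R)}$ is $b_{\phi_0}$, regarded as a cocycle in $\check T$.

The algebraic character $\kappa'$ defines a real homomorphism $T\to\operatorname{Res}_{\mathbb C/\mathbb R}\mathbb G_m$. The character $z/|z|$ of $\mathbb C^\times$ has parameter $z\mapsto(z/|z|,\bar z/|z|)$, $j\mapsto(-1,1)$. By functoriality and (5.1), the character $\kappa'/|\kappa'|$ has parameter
$$z\mapsto(z/|z|)^{\kappa'+\theta\kappa'}=(z/|z|)^\beta,\qquad j\mapsto\kappa'(-1).$$
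This differs from $b_{\phi_0}$ only by the factor $(\kappa-\kappa')(-1)$ at $j$. Galois negates $\kappa-\kappa'$, so that factor is the coboundary of $(\kappa-\kappa')(i)$.

*Step 3: $\det_{\mathfrak u\cap\mathfrak p}=\kappa'$ on $T_0\cap K$.* Let $t\in T_0\cap K$ and $\alpha\in U$. Since $\theta t=t$ and $\Lambda$ is trivial on $t$, Lemma 1 gives
$$(\theta\alpha)(t)=\alpha(t),\qquad\alpha^*(t)=\alpha(t)^{-1},\qquad\alpha(t)=1\ \text{ if }\alpha=\alpha^*.$$

The space $\mathfrak u\cap\mathfrak p$ has one $t$-eigenvector, of eigenvalue $\alpha(t)$, for each noncompact imaginary root $\alpha\in U$ and for each pair $\{\alpha,\theta\alpha\}\subset U$ with $\alpha\ne\theta\alpha$. Because $\sigma_x$ commutes with $\theta$, the involution $*$ permutes these indices.

Two indices exchanged by $*$ contribute $1$ to the determinant. So does a $*$-fixed root. The remaining indices are the pairs with $\theta\alpha=\alpha^*\neq\alpha$, and each meets $R$ once. Hence
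$$\det(t\mid\mathfrak u\cap\mathfrak p)=\prod_{\alpha\in R,\ \theta\alpha=\alpha^*}\alpha(t).$$
These $\alpha$ are the fixed points of $\alpha\mapsto\theta\alpha^*$ on $R'$. The other elements of $R'$ cancel in pairs in $\kappa'(t)$. So the product equals $\kappa'(t)$.

*Step 4: passage to $L_0$.* The group $L_0\cap K$ preserves the nondegenerate form $\operatorname{Kil}(u,\sigma_xv)$ on $\mathfrak u\cap\mathfrak p$, where $\operatorname{Kil}$ is the Killing form. So $\det_{\mathfrak u\cap\mathfrak p}$ takes the values $\pm1$ on it. The character $\chi_0$ is also locally constant there, because $d\chi_0=\beta/2\in\Lambda_{\mathbb Q}$.

Since $T$ is maximally split, $L(\mathbb R)=T(\mathbb R)\,L_{\rm der}(\mathbb R)_e$. Thus $T_0\cap K$ meets every component of $L_0\cap K$. Steps 2 and 3 now give
$$\chi_0\cdot{\det}_{\mathfrak u\cap\mathfrak p}=1\quad\text{on }L_0\cap K.\tag{5.2}$$

*Step 5: counting.* The parameters of type $\tau$ are the products $b\phi_0$ with $b\in Z^1(W_{\mathbb R},\check A_X)$. Two of them with restriction to $\mathbb C^\times$ given by $c$ can be conjugate only under $\check A_X$. The Langlands correspondence for tori therefore identifies $\mathcal P(c)$ with the set of unitary characters $\zeta$ of $A_c(\mathbb R)$ satisfying
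$$d\zeta=c-\rho_U-\beta/2 .$$
Under this identification, $\chi_{a,\phi}=\chi_0\cdot\zeta|_{L(\mathbb R)}$.

Let $\chi\in\mathcal E(x,a)$. The differential of $\chi\chi_0^{-1}$ is $c-\rho_U-\beta/2\in\Lambda_{\mathbb C}$, and by (5.2) this character is trivial on $L_0\cap K$. It is therefore trivial on $L_0(\mathbb R)$. So it is a character of a subgroup of index $m_a$ in $A_c(\mathbb R)$, and it has exactly $m_a$ extensions $\zeta$.

Conversely, if $L_0=L\cap H_x$, then (5.2) shows that every $\chi_0\zeta$ satisfies (4.1). ∎

## 6. Proofs of Theorems A and B

Fix $(J,\lambda)$ and let $\nu$ move in its open cone. The groups $L_a,M_a,P_a$ and the variety $X_a$ stay fixed. The parameters $\phi$ and the characters $\chi$ change by corresponding unramified twists. So the choices below can be made once for each of countably many families, and they are measurable.

**Proof of Theorem A.** For each term $(a,x,\chi)$ in Proposition 6, Proposition 7 provides $\phi\in\mathcal P(c)$ with $\chi_{a,\phi}=\chi$. Choose one, and let $\mathcal H_\phi$ be the sum of the terms assigned to $\phi$. By Proposition 4 this is a finite sum of members of the packet of $\psi_\phi$.

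The infinitesimal character varies with $\nu$. So the discrete spectrum comes from the families with $\Lambda_{\mathbb R}^\tau=0$, which are those for which $S_\phi=\check A_X^\tau$ is finite. ∎

**Proof of Theorem B.** Now $\Lambda=\Lambda_0$, so $X_a$ is an $A_c$-torsor by Lemma 5. If it has a real point, then $X_a(\mathbb R)/L_a(\mathbb R)$ has exactly $m_a$ elements. By Proposition 7, the set $\mathcal E(x,a)$ is independent of $x$, and $\mathcal P(c)$ maps onto it with fibres of size $m_a$. Hence
$$\bigoplus_{x\in X_a(\mathbb R)/L_a(\mathbb R)}\ \bigoplus_{\chi\in\mathcal E(x,a)}\pi(a,\chi)\cong\bigoplus_{\phi\in\mathcal P(c)}\pi(a,\phi).$$
Substituting in Proposition 6, we may take
$$\mathcal H_\phi=\bigoplus_{a\,:\,X_a(\mathbb R)\ne\emptyset}\pi(a,\phi).$$
This is the moment map description.

Tate–Nakayama duality gives $H^1(\mathbb R,A_c)=\pi_0(S_\phi)^\vee$, a group killed by $2$. Define $\omega_\phi$ to be the class of the torsor $X_{a_0}$.

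The torsor $X_a$ is the twist of $X_{a_0}$ by the class of $a$ in $H^1(\mathbb R,L_{a_0})$. This remains true when $a$ belongs to another pure inner form. Kottwitz's map is functorial for $L_{a_0}\to A_c$, so
$$[X_a]=\omega_\phi\cdot\langle a,\cdot\rangle|_{S_\phi}.$$
A torsor has a real point exactly when its class is trivial. ∎

## 7. The character $\omega_\phi$ and nonvanishing

Assume that $G$ is quasi-split and that $X$ has no roots of type N. The open orbit of a real Borel subgroup contains a real point $x$, because $X(\mathbb R)$ is Zariski dense. This gives a triple $(x,A,Q)$ defined over $\mathbb R$. Write $\sigma=\sigma_x$.

For a simple restricted root $\alpha$ of $A$, the quadratic form $\operatorname{Kil}(v,\sigma v)$ on the root space $\mathfrak g_\alpha$ is nondegenerate. Say that $\alpha$ has *negative type* if $\mathfrak g_\alpha$ is defined over $\mathbb R$ and this form is negative definite on its real points.

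Fix $c\in\mathcal C$ and identify $J$ with a set of simple restricted roots. Let $h_\alpha\in\mathfrak a$ be the Killing dual of $\alpha$. Define $Y\in\sum_{\alpha\in J}\mathbb Rh_\alpha$ by
$$\alpha(Y)=\begin{cases}1&\text{if }\alpha\in J\text{ has negative type},\\0&\text{for the other }\alpha\in J.\end{cases}\tag{7.1}$$
Then $Y$ is real and $\tau Y=-Y$. The proof will show that $Y$ lies in $\operatorname{Hom}(\Lambda,\mathbb Z)=X^*(\check A_X)$.

**Proof of Theorem C.**

*The base point.* Let $M$ be the centralizer of $\nu$. Let $h=\sum_{\alpha\in J}r_\alpha h_\alpha$ satisfy $\alpha(h)=2$ for all $\alpha\in J$. The coefficients $r_\alpha$ are positive. Choose $e_\alpha\in\mathfrak g_\alpha$, compatibly with complex conjugation, so that
$$\operatorname{Kil}(e_\alpha,\sigma e_\alpha)=(-1)^{\alpha(Y)}r_\alpha .$$
Put $e=\sum e_\alpha$ and $f=\sum(-1)^{\alpha(Y)}\sigma e_\alpha$.

The bracket $[e_\alpha,\sigma e_\alpha]$ centralizes $A$ and is negated by $\sigma$. So it lies in $\mathfrak a$ and equals $\operatorname{Kil}(e_\alpha,\sigma e_\alpha)h_\alpha$. The brackets $[e_\alpha,\sigma e_{\alpha'}]$ vanish for $\alpha\ne\alpha'$. Hence $(e,h,f)$ is a real $\mathfrak{sl}_2$-triple in $\mathfrak m$. Set
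$$t=\exp(\pi iY/2),\qquad x'=tx,\qquad g=\exp\big(\tfrac{\pi i}{4}(e+f)\big).$$
The involutions at $x'$ and at $\overline{x'}=t^{-1}x$ are $\operatorname{Ad}(t^{\pm2})\sigma$. Both exchange $e$ and $f$, so $g$ fixes both points.

The element $g^{-1}\bar g=g^{-2}$ lies in $M\cap H_{x'}$ and sends $h$ to $-h$. It therefore normalizes $Z_M(h)=L$ and $A$, and acts on $A$ by $w$. Regard $c$ as an element of $\mathfrak a^*$ and put $a_0=g\cdot c$. Then
$$\bar a_0=g\cdot(\tau\lambda-i\tau\nu)=-a_0,$$
so $a_0\in\Omega_c$.

*The character.* The points $x'$ and $\overline{x'}=t^{-2}x'$ lie in the fibre over $c$ and are fixed by $g$. So they lie in $X_{a_0}$, and the class of this torsor is represented by $\exp(-\pi iY)\in A_c(\mathbb C)$.

Since $\tau Y=-Y$, the cocycle condition says that $\exp(2\pi iY)=1$ in $A_c$. Thus $Y\in X^*(\check A_X)$. Tate–Nakayama duality then gives
$$\omega_\phi=Y|_{S_\phi}.$$

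*Nonvanishing.* Choose a Cartan involution of $M$ with $\theta e=-f$ and $\theta h=-h$. A computation in $\mathfrak{sl}_2$ gives
$$h'=\operatorname{Ad}(g)h=-i(e-f)\in\mathfrak k,\qquad e'=\operatorname{Ad}(g)e=\tfrac12(e+f-ih)\in\mathfrak p .$$
The parabolic $\mathfrak q=\mathfrak q_{a_0}\cap\mathfrak m$ is the Jacobson–Morozov parabolic of the even nilpotent element $e'$. So $e'\in\mathfrak u\cap\mathfrak p$ is a Richardson element, and it lies in only finitely many conjugates of $\mathfrak u$.

We now use a standard argument (compare [BB]). The module $A_{\mathfrak q}(\chi)$ is the space of sections of a twisted $\mathcal D$-module $\mathcal M$ supported on a closed orbit in the partial flag variety of $M$. For its natural good filtration, $\operatorname{gr}\mathcal M$ is a line bundle on the conormal bundle of that orbit, whose fibre is $\mathfrak u\cap\mathfrak p$.

The moment map of this conormal bundle is proper, and its fibre over $e'$ is finite and nonempty. After localizing at $e'$, therefore, $H^0(\operatorname{gr}\mathcal M)$ is nonzero and all higher cohomology vanishes. The spectral sequence of the filtration gives $\Gamma(\mathcal M)\neq0$. Hence $\pi(a_0,\phi)\neq0$ for every $\phi\in\mathcal P(c)$.

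*Split groups.* Suppose $G$ is split, and take $T\supset A$ split. A restricted root space of dimension at least two contains a real root vector for a root not fixed by $*$. That vector is isotropic. So only a root with diagram $A_1$ can have negative type.

For such a root, let $v$ be a real root vector. The two colours attached to the root correspond to the two fixed points on $\mathbb P^1$ of the torus with Lie algebra $\mathbb C(v+\sigma v)$. They are real exactly when this torus is split, that is, when $\operatorname{Kil}(v,\sigma v)>0$.

If all colours are real, it follows that $Y=0$. Then $\omega_\phi=1$, and $\mathcal H_\phi$ contains $\pi(a_0,\phi)\neq0$. ∎

**Example.** Let $G=PGL_4$ act on the variety $X$ of complex structures on $\mathbb R^4$. Then $\Delta_X=\{\alpha_1+\alpha_3,\alpha_2\}$ and $\check G_X=Sp_4$, and there are no roots of type N.

Take $J=\{\alpha_2\}$. The corresponding rank-one space is $SL_2(\mathbb R)/SO(2)$, so $\alpha_2$ has negative type. By Theorem C, $\omega_\phi$ is the nontrivial character of the component group of $S_\phi=\mathbb C^\times\times\{\pm1\}$.

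On the other hand, $L_{a_0}\cong\mathbb G_m\times\operatorname{Res}_{\mathbb C/\mathbb R}\mathbb G_m$ has trivial $H^1$. So $a_0$ is the only index in the packet, even over all pure inner forms. By Theorem B, $\mathcal H_\phi=0$ on every pure inner form, for a set of $\phi$ of positive measure. Thus the nonvanishing statement needs a rationality hypothesis on $X$, even when $G$ is split and adjoint.
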